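\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
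\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}

\title[Undecidability of linearity for hyperbolic groups]{Undecidability of linearity and of the Anosov property for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm can decide, from a finite presentation of a word hyperbolic group, whether the group is linear, whether it is isomorphic to a discrete linear group, or whether it admits an Anosov representation. More precisely, we construct a recursive family of torsion-free, residually finite hyperbolic groups, each of which is either Anosov and linear over $\Z$, or not linear over any field, and we show that the two cases cannot be told apart. In particular, the least dimension of a faithful representation of an Anosov group has no computable bound.
\end{abstract}

\maketitle

\section{Introduction}

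The word hyperbolic groups of Gromov \cite{Gromov} were modelled on discrete groups of matrices, namely uniform lattices and convex-cocompact subgroups of rank one Lie groups. They also have a very good algorithmic theory: even the isomorphism problem is solvable in this class \cite{Sela,DG}. In \cite{TT}, Tholozan and Tsouvalas ask which hyperbolic groups can be realised geometrically, as discrete or Anosov subgroups of linear Lie groups. This paper is about the algorithmic form of their question.

\begin{question}
Can one recognise, from a presentation, the hyperbolic groups which have a geometric realisation?
\end{question}

Much is known on either side. The Anosov representations of Labourie \cite{Labourie} and Guichard--Wienhard \cite{GW} extend convex-cocompactness to higher rank. They exist for all cubulated hyperbolic groups, by Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ}, and for many amalgams, by Danciger--Gu\'eritaud--Kassel \cite{DGK} and Dey--Tsouvalas \cite{DeT}. On the other hand, M.~Kapovich \cite{Kap} deduced from the superrigidity of lattices in $\Sp(k,1)$ that some hyperbolic groups are not linear. Further examples were found in \cite{CST,TT}, and residually finite ones in \cite{TT2}. For doubles of uniform lattices in $\Sp(k,1)$, $k\geq2$, the work of Douba--Tsouvalas \cite{DoT} gives a necessary and sufficient condition for linearity. Our main result is that no effective criterion exists in general.

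\begin{theorem}\label{t:main}
There is no algorithm which takes as input a finite presentation of a torsion-free, residually finite, word hyperbolic group $\Lambda$ and decides whether $\Lambda$ is linear. The same holds for each of the following properties:
\begin{itemize}
\item $\Lambda$ embeds in $\SL(d,\Z)$ for some $d$;
\item $\Lambda$ has a discrete and faithful representation into $\GL(d,\R)$ for some $d$;
\item $\Lambda$ has an Anosov representation into some semisimple linear Lie group.
\end{itemize}
There is not even an algorithm which halts exactly when the property fails.
\end{theorem}

The Adian--Rabin theorem does not apply here, since the input is promised to be hyperbolic. The closest earlier result that we know is due to Bridson and Wilton \cite[Thm.~D]{BW}: one cannot decide whether a hyperbolic group has a linear representation with infinite image. Their representations come from the quotient in a Rips construction, and give no information on faithfulness. A hyperbolic group which is not residually finite has recently been announced \cite{OAI}. We do not use it, and all our groups are residually finite.

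\subsection{Linearity and non-linearity}

We say that an element $w$ of a group $Q$ \emph{survives} if it has non-trivial image in some finite quotient of $Q$. Slobodskoi \cite{Slo} proved that this is undecidable. We deduce Theorem \ref{t:main} from the following statement.

\begin{theorem}\label{t:encoding}
There is an algorithm which, given a finite presentation of a group $Q$ and a word $w$ in its generators, outputs a finite presentation of a torsion-free, residually finite, word hyperbolic group $\Lambda$ with the following properties.
\begin{enumerate}
\item If $w$ survives, then $\Lambda$ has a faithful Anosov representation into $\SL(d,\CC)$ for some $d$, and $\Lambda$ embeds in $\SL(8d,\Z)$.
\item If $\Lambda$ has a faithful representation of dimension $d$ over some field, then $w$ acts non-trivially in a complex representation of $Q$ of dimension at most $d^2$. In particular, if $w$ does not survive, then $\Lambda$ is not linear over any field.
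\item $\Lambda$ is an amalgamated product $\Lambda_0\ast_F\Gamma$, where $\Lambda_0$ is a convex-cocompact subgroup of some $\Sp(k,1)$, $\Gamma$ is a uniform lattice in $\Sp(4,1)$, and $F$ is malnormal and quasi-convex in $\Gamma$. The pair $(\Gamma,F)$ does not depend on $(Q,w)$.
\end{enumerate}
\end{theorem}

So linearity is already undecidable for a single amalgamation of two convex-cocompact groups. The theorem also shows that, when geometric realisations exist, they may occur only in extremely large dimension.

\begin{corollary}\label{c:dimension}
For every computable function $f:\mathbb N\to\mathbb N$, there is a torsion-free Anosov group with a presentation of some length $l$ which has no faithful representation of dimension at most $f(l)$ over any field.
\end{corollary}

\subsection{Further questions and perspectives}

Kapovich--Leeb--Porti \cite{KLP1} gave a procedure which halts exactly when a given representation is Anosov. We know of no such procedure for faithfulness.

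\begin{ques}
Is the set of finite presentations of linear hyperbolic groups recursively enumerable?
\end{ques}

Our Anosov representations take values in groups of higher rank, and this leaves the following open.

\begin{ques}
Can one decide whether a hyperbolic group has a convex-cocompact representation into some Lie group of rank one?
\end{ques}

\subsection{Strategy of the proofs}

We fix a lattice $\Gamma<\Sp(4,1)$ containing three copies of a lattice $W<\Sp(1,1)$. To a finite set of points and a family of triples of points, we associate a hyperbolic group: we take one copy of $W$ for each point and one copy of $\Gamma$ for each triple, and glue them according to incidence.

As in \cite{CST,TT}, superrigidity forces a linear representation of this group to satisfy relations which hold only in the Zariski closures of the lattices. Here the closure of each copy of $W$ contains a distinguished reflection, and the three reflections of a triple generate the symmetric group $\mathfrak S_3$. So a faithful representation gives a configuration of involutions, and such a configuration can encode a representation of $Q$. The configurations are modelled on Dowling geometries \cite{Dowling}. The idea of combining these with Slobodskoi's theorem is due to K\"uhne and Yashfe \cite{KY1,KY2}, who used it for representations of matroids. Related groups generated by involutions appear in \cite{RTV}.

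The main work is the converse, which turns a configuration into a \emph{faithful} representation. This is a combination theorem (Theorem \ref{t:anosov}) in the spirit of Baker--Cooper \cite{BC} and Dey--Tsouvalas \cite{DeT}, with two additional features. The gluing pattern may contain cycles. Moreover, the congruence level of $\Gamma$ does not depend on the pattern or on the dimension of the representation, which may be infinite. This is essential, because $\Lambda$ must be written down before any finite quotient of $Q$ is known.

Section \ref{s:background} contains background and defines the lattices. In Section \ref{s:groups} we construct the groups and prove that they are hyperbolic. Section \ref{s:anosov} proves the combination theorem, and Section \ref{s:superrigidity} applies superrigidity. In Section \ref{s:proofs} we encode $(Q,w)$ and prove the results stated above.

\section{Background}\label{s:background}

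\subsection{Anosov representations}

Let $\sigma_1(g)\geq\dots\geq\sigma_d(g)$ be the singular values of $g\in\SL(d,\CC)$. Following \cite{KLP2,BPS}, a representation $\rho$ of a finitely generated group $\Lambda$ into $\SL(d,\CC)$ is \emph{$k$-Anosov} if there are $c,C>0$ such that
\[
\log\frac{\sigma_k(\rho(\lambda))}{\sigma_{k+1}(\rho(\lambda))}\geq c|\lambda|_\Lambda-C\qquad\text{for all }\lambda\in\Lambda,
\]
where $|\cdot|_\Lambda$ is a word length. Anosov representations into any semisimple linear group are quasi-isometric embeddings. So they are discrete and faithful when $\Lambda$ is torsion-free. In rank one, quasi-isometric embeddings are the same as convex-cocompact representations.

\subsection{Graphs of groups and finite quotients}

We use the following form of the Bestvina--Feighn theorem.

\begin{theorem}[\cite{BF}, see also \cite{IK}]\label{t:BF}
Consider a finite graph of hyperbolic groups whose edge maps are quasi-isometric embeddings. Suppose that, for some $k$, every segment of length $k$ in the Bass--Serre tree has trivial pointwise stabiliser. Then the fundamental group is hyperbolic.
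\end{theorem}

The source of undecidability is the following.

\begin{theorem}[Slobodskoi \cite{Slo}, see {\cite[Thm.~2.1]{BW}}]\label{t:Slo}
There is a finitely presented group in which the set of words that survive is recursively enumerable but not recursive.
\end{theorem}

By Malcev's theorem, finitely generated linear groups are residually finite. So an element of a finitely generated group survives if and only if it acts non-trivially in some finite-dimensional representation.

\subsection{The lattices}

Let $L$ be the $\Z[\sqrt2]$-module generated by $\alpha_1,\alpha_2,\alpha_3,\tau_1,\tau_2,\tau_3$, with the single relation $\alpha_1+\alpha_2+\alpha_3=0$. It is free of rank $5$. We give it the symmetric form
\[
\langle\alpha_a,\alpha_b\rangle=3\delta_{ab}-1,\qquad
\langle\alpha_a,\tau_b\rangle=0,\qquad
\langle\tau_a,\tau_b\rangle=\delta_{ab}-\sqrt2 .
\]
This form has signature $(4,1)$, and its Galois conjugate is positive definite. Let $\HH$ be Hamilton's quaternions, and let $\cO\subset\HH$ be the $\Z[\sqrt2]$-span of the standard basis. The form extends to a Hermitian form on the right $\HH$-module $U=L\otimes\HH$, by $\langle xq,yq'\rangle=\bar q\langle x,y\rangle q'$. Let $G\cong\Sp(4,1)$ be its isometry group.

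For $\xi,\eta\in U$, we write $\xi\eta^\dagger$ for the endomorphism $x\mapsto\xi\langle\eta,x\rangle$. The adjoint of an endomorphism $X$ is denoted by $X^\dagger$. The endomorphisms $(xq)y^\dagger$, with $x,y\in L$ and $q\in\cO$, span over $\Z$ a ring without unit
\[
\cR\cong L\otimes\cO\otimes L,
\]
where tensor products are over $\Z[\sqrt2]$. This ring is stable under $\dagger$ and has finite index in $\mathrm{End}_\cO(L\otimes\cO)$. For $n\geq1$, set
\[
\Gamma(n)=G\cap(1+n\cR).
\]
These are arithmetic lattices in $G$, and they are uniform because the conjugate form is definite (see \cite{Morris}). The group $\Gamma(n)$ is normal of finite index in $\Gamma(1)$, and it is torsion-free for $n\geq3$.

Let $L_*$ be the module with orthogonal basis $\alpha,\tau$, where $\langle\alpha,\alpha\rangle=2$ and $\langle\tau,\tau\rangle=1-\sqrt2$. The same construction gives uniform lattices $W(n)$ in the isometry group $G_*\cong\Sp(1,1)$ of $L_*\otimes\HH$. There are six isometric embeddings
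\[
\iota_a^\pm:L_*\to L,\qquad \alpha\mapsto\pm\alpha_a,\quad\tau\mapsto\tau_a\qquad(a=1,2,3).
\]
Extending isometries by the identity on the orthogonal complement gives embeddings $G_*\to G$, also denoted by $\iota_a^\pm$. Put
\[
L_a=\iota_a^\pm(L_*),\qquad\cR_a=L_a\otimes\cO\otimes L_a\subset\cR,\qquad
W_a(n)=\iota_a^\pm(W(n))=G\cap(1+n\cR_a).
\]
We also set $L_0=0$, $\cR_0=0$ and $W_0(n)=\{1\}$. Note that for $a\neq b$ the sum $L_a+L_b$ is direct, and is a direct summand of $L$.

\subsection{Quaternionic hyperbolic spaces}

Let $\XX$ and $\YY$ be the symmetric spaces of $G$ and $G_*$. Their boundaries are the sets of isotropic lines in $U$ and in $L_*\otimes\HH$. The totally geodesic subspaces $\YY_a=\iota_a^\pm(\YY)$ have pairwise disjoint boundaries.

Fix a basis of $U$ in which the form is $\mathrm{diag}(1,1,1,1,-1)$. It defines a Euclidean norm $\|\cdot\|$ on $U$ and a base point $o\in\XX$. For each unit vector $\xi$ there is a unit vector $\xi^\vee$ with $\langle\xi^\vee,\xi\rangle=1$. We write $|g|=d(o,go)$ for $g\in G$. With the usual normalisation of the metric, the Cartan decomposition gives
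\begin{equation}\label{e:cartan}
g=e^{|g|}\,\xi_g\eta_g^\dagger+E_g,\qquad\|E_g\|\leq1,
\end{equation}
where $\xi_g,\eta_g$ are isotropic unit vectors. If $|g|>0$, then $[\xi_g]$ and $[\eta_g]$ are the endpoints of the rays from $o$ through $go$ and through $g^{-1}o$.

\section{Hyperbolic groups from triple systems}\label{s:groups}

\begin{definition}
A \emph{triple system} $\cT$ consists of a finite non-empty set $I$ of points and a finite family of triples. A triple $t$ is given by three distinct points $t_1,t_2,t_3$ and three signs $s_{t,1},s_{t,2},s_{t,3}$. Every point must belong to some triple. The system is \emph{sparse} if two different triples have at most one point in common.
\end{definition}

We write $\iota_{t,a}=\iota_a^{s_{t,a}}$. Take a copy $W_i$ of $W(n)$ for each point $i$, and a copy $\Gamma_t$ of $\Gamma(n)$ for each triple $t$. We define $\Lambda_n(\cT)$ as the quotient of their free product in which $h\in W_{t_a}$ is identified with $\iota_{t,a}(h)\in\Gamma_t$, for all $t$, $a$ and $h$.

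The arithmetic input for the study of these groups is a separation property for double cosets. Congruence subgroups are used for a similar purpose in \cite{BHW}.

\begin{lemma}\label{l:separation}
For every $R>0$, the following holds for all large enough $n$. Let $a,b\in\{0,1,2,3\}$ and $\gamma\in\Gamma(n)$. If $|h\gamma h'|\leq R$ for some $h\in W_a(1)$ and $h'\in W_b(1)$, then $\gamma\in W_a(n)W_b(n)$.
\end{lemma}

\begin{proof}
The case $a=b\neq0$ reduces to the case $a=0$, by writing $h\gamma h'=(h\gamma h^{-1})(hh')$. So we may assume that $L_a\oplus L_b$ is a direct summand of $L$. Only finitely many $g\in\Gamma(1)$ satisfy $|g|\leq R$, so it is enough to treat one value $g$ of $h\gamma h'$. Consider the additive map
\[
D:\cR_a\oplus\cR_b\to\cR,\qquad D(X,Y)=Y-Xg .
\]
The terms $Xg$ and $Y$ lie in the independent summands $L_a\otimes\cO\otimes L$ and $L_b\otimes\cO\otimes L$ of $\cR$. If $D(X,Y)\in k\cR$ for an integer $k$, then $Y$, $Xg$ and $X=(Xg)g^{-1}$ all lie in $k\cR$. Therefore
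\begin{equation}\label{e:primitive}
D^{-1}(k\cR)=k(\cR_a\oplus\cR_b)\qquad\text{for all }k\geq1 .
\end{equation}
So $D$ is injective and its cokernel is free abelian.

Suppose that $g=h\gamma h'$ as in the statement, and write $h^{-1}=1+X$ and $h'=1+Y$. Then $(1+X)g\equiv1+Y$ modulo $n\cR$, that is, $D(X,Y)\equiv g-1$. If this occurs for only finitely many $n$, there is nothing to prove. Otherwise the class of $g-1$ in the cokernel is divisible by infinitely many integers, so $g-1=D(X_0,Y_0)$ for some $X_0,Y_0$. By \eqref{e:primitive}, we have $(X,Y)\equiv(X_0,Y_0)$ modulo $n(\cR_a\oplus\cR_b)$ whenever $g=h\gamma h'$ at level $n$. Hence $(1+X_0)^\dagger(1+X_0)-1$ lies in $n\cR$ for infinitely many $n$, and must vanish. Thus $1+X_0\in W_a(1)$, and likewise $1+Y_0\in W_b(1)$. Finally $g=(1+X_0)^{-1}(1+Y_0)$, so
\[
\gamma=(1+X)(1+X_0)^{-1}\cdot(1+Y_0)(1+Y)^{-1}\in W_a(n)W_b(n).\qedhere
\]
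\end{proof}

\begin{lemma}\label{l:malnormal}
For all large enough $n$, the subgroup $F$ generated by $W_1(n)$, $W_2(n)$ and $W_3(n)$ is their free product, and it is quasi-convex and malnormal in $\Gamma(n)$.
\end{lemma}

\begin{proof}
The boundaries of the $\YY_a$ are disjoint. So the Gromov products $(ho\,|\,h'o)_o$, for $h\in W_a(1)$, $h'\in W_b(1)$ and $a\neq b$, are bounded. The least value of $|\gamma|$ on $\Gamma(n)\smallsetminus\{1\}$ tends to infinity with $n$. Hence, for large $n$ and any reduced word $h_1\cdots h_m$ in the three subgroups, the broken geodesic with vertices $o,h_1o,h_1h_2o,\dots$ is a quasi-geodesic, with constants independent of $n$. This shows that $F$ is the free product and is quasi-convex.

Since $W_a(1)$ acts cocompactly on $\YY_a$, these broken geodesics stay uniformly close to the set
\[
Z=\bigcup_{a=1}^3F\,W_a(1)\,o .
\]
By the Morse lemma there is $R_1$, independent of $n$, such that every geodesic joining two limit points of $F$ lies within $R_1$ of $Z$. Let $\gamma\in\Gamma(n)$, and suppose that $F\cap\gamma F\gamma^{-1}$ has a non-trivial element. This element is loxodromic, and its axis lies within $R_1$ of both $Z$ and $\gamma Z$. So $|hf\gamma f'h'|\leq2R_1$ for some $f,f'\in F$, $h\in W_a(1)$ and $h'\in W_b(1)$. For large $n$, Lemma \ref{l:separation} gives $f\gamma f'\in W_a(n)W_b(n)$, hence $\gamma\in F$.
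\end{proof}

\begin{proposition}\label{p:hyperbolic}
There is $n_0\geq3$ such that, for every $n\geq n_0$ and every triple system $\cT$, the group $\Lambda_n(\cT)$ is torsion-free and hyperbolic. The groups $\Gamma_t$ and the free product of all the $W_i$ embed in it.
\end{proposition}

\begin{proof}
By Lemma \ref{l:malnormal}, $\Lambda_n(\cT)$ is the fundamental group of a star-shaped tree of groups. The central vertex group is the free product of the $W_i$. The leaves are the $\Gamma_t$, attached along the free factors $W_{t_1}\ast W_{t_2}\ast W_{t_3}\cong F$. The vertex groups are torsion-free and hyperbolic, and the edge maps are quasi-isometric embeddings. A segment of length $3$ in the Bass--Serre tree has an interior vertex lying above a leaf, so its stabiliser is trivial by malnormality. Theorem \ref{t:BF} applies.
\end{proof}

\section{Anosov representations from realisations}\label{s:anosov}

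\subsection{Realisations}

Let $\Omega$ be a non-empty finite or countable set, and let $M=\ell^2(\Omega,\CC)$. Let $\cU$ be the group of unitary operators on $M$ given by monomial matrices whose non-zero entries are sixth roots of unity. Set $\zeta=\exp(2\pi\sqrt{-1}/24)$, and let $\cA$ be the $\Z[\zeta]$-span of $\cU$. This ring is stable under taking adjoints. The ring $\Z[\zeta]$ contains $\sqrt2$ and $\sqrt{-1}$, so it is dense in $\CC$. Hence the norm closure $\overline\cA$ contains the complex span of $\cU$.

For a finite set $P$ and $k\in P$, let $e_k:M\to M^P$ be the inclusion of the $k$-th coordinate. A \emph{root} is an operator of the form $e_ku-e_lu'$, with $k\neq l$ and $u,u'\in\cU$.

\begin{definition}
A \emph{realisation} of $\cT$ over $\Omega$ consists of roots $\ell_i:M\to M^P$, for $i\in I$, and of elements $u_{t,a}\in\cU$, such that the operators $\ell_{t,a}=s_{t,a}\,\ell_{t_a}u_{t,a}$ satisfy
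\[
\ell_{t,a}^*\ell_{t,b}=-1\qquad\text{for all triples $t$ and all }a\neq b .
\]
\end{definition}

Since $\ell_{t,a}^*\ell_{t,a}=2$, this forces $\ell_{t,1}+\ell_{t,2}+\ell_{t,3}=0$. So $\alpha_a\mapsto\ell_{t,a}$ extends to a linear map $\ell_t$ on the real plane spanned by the $\alpha_a$, with $\ell_t(x)^*\ell_t(y)=\langle x,y\rangle$. Let $\nu_a$ be a vector of this plane with $\langle\nu_a,\nu_a\rangle=1$ and $\langle\nu_a,\alpha_a\rangle=0$.

\begin{definition}
A realisation is \emph{$\delta$-regular} if:
\begin{itemize}
\item[(R1)] $\|\ell_t(\nu_a)^*\ell_{t'}(\nu_b)\|\leq2/3$ whenever $t\neq t'$ and $t_a=t'_b$;
\item[(R2)] there are unitaries $f_i,f_t\in\overline\cA$, indexed by the points and the triples, such that $\|f_{t_a}u_{t,a}-f_t\|\leq\delta$ for all $t$ and $a$.
\end{itemize}
\end{definition}

Condition (R1) says that the planes of adjacent triples meet at a definite angle. Condition (R2) says that the $u_{t,a}$ are close to $1$ after a change of frames.

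\begin{theorem}\label{t:anosov}
There are $\delta>0$ and $n\geq n_0$ with the following property. Let $\cT$ be any sparse triple system with a $\delta$-regular realisation over some $\Omega$. Then $\Lambda_n(\cT)$ is residually finite. If $\Omega$ is finite, then $\Lambda_n(\cT)$ has a faithful $2|\Omega|$-Anosov representation into some $\SL(d,\CC)$, with image in $\SL(d,\Z[\zeta])$.
\end{theorem}

The proof occupies the rest of this section. We fix $\cT$ and a $\delta$-regular realisation, with $\delta\leq1$. A constant is \emph{absolute} if it does not depend on $n$, $\delta$, $\cT$, $\Omega$ or the realisation. The notation $O(\delta)$ refers to absolute constants.

\subsection{Construction of the representation}\label{ss:construction}

We first define $B_{ij}=B_{ji}^*\in\cA$ for $i,j\in I$. Set $B_{ii}=1-\sqrt2$. If $i=t_a$ and $j=t_b$ with $a\neq b$, set $B_{ij}=-\sqrt2\,u_{t,a}u_{t,b}^*$. This is unambiguous because $\cT$ is sparse. For the remaining pairs, choose $B_{ij}\in\cA$ within $\delta$ of $-\sqrt2f_i^*f_j$. By (R2),
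\begin{equation}\label{e:B}
f_iB_{ij}f_j^*=\delta_{ij}-\sqrt2+O(\delta)\qquad\text{for all }i,j\in I.
\end{equation}
Let $B$ be the self-adjoint operator $1\oplus(B_{ij})$ on $M^{P\sqcup I}$. We do not need it to be invertible.

Put $V=M^{P\sqcup I}\otimes\CC^2$ and $M'=M\otimes\CC^2$. The operators defined so far act on the first tensor factors. The quaternions act on $\CC^2$ in the standard way, so that $q^*=\bar q$ and $\cO\subset\Mat_2(\Z[\zeta])$. For each triple $t$, define a right $\HH$-linear map $j_t$ from $U$ to the space of operators $M'\to V$ by
\[
j_t(\alpha_a)=\ell_{t,a},\qquad j_t(\tau_a)=e_{t_a}u_{t,a}.
\]
Write $j_t(\eta)^\dagger=j_t(\eta)^*B$. By the choice of $B$,
\begin{equation}\label{e:isometry}
j_t(\eta)^\dagger j_t(\xi)=\langle\eta,\xi\rangle\qquad\text{for all }\eta,\xi\in U .
\end{equation}
The rule $\xi\eta^\dagger\mapsto j_t(\xi)j_t(\eta)^\dagger$ defines an $\R$-linear map $J_t:\mathrm{End}_\HH(U)\to\mathrm{End}(V)$. It is multiplicative by \eqref{e:isometry}, so
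\[
\rho_t(g)=1+J_t(g-1)
\]
is a representation of $G$.

If $t_a=i$, then $j_t\circ\iota_{t,a}$ sends $\alpha$ to $\ell_iu_{t,a}$ and $\tau$ to $e_iu_{t,a}$. The unitary $u_{t,a}$ cancels in $j_t(\xi)j_t(\eta)^\dagger$. Therefore
\begin{equation}\label{e:agree}
\rho_t\circ\iota_{t,a}=\rho_{t'}\circ\iota_{t',b}\quad\text{on }G_*,\qquad\text{whenever }t_a=t'_b.
\end{equation}
Thus the $\rho_t$ define a representation $\rho$ of $\Lambda_n(\cT)$ on $V$. By the definition of $\Gamma(n)$,
\begin{equation}\label{e:integral}
\rho(\Lambda_n(\cT))\subset1+n\Mat_N(\cA),\qquad N=2|P|+2|I|.
\end{equation}

The norm of $B$ grows with $|I|$, so we will use the equivalent norm on $V$ given by
\[
\|x\|'=\|x\|+\sup\big\{\|j_t(\eta)^\dagger x\|:\ t\text{ a triple},\ \|\eta\|=1\big\}.
\]
For unit vectors $\xi,\eta$, the operators $j_t(\xi)$ and $j_{t'}(\eta)^\dagger j_t(\xi)$ have absolutely bounded norms, since each involves a bounded number of roots and of entries $B_{ij}$. So there is an absolute $C\geq1$ such that
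\begin{equation}\label{e:norms}
\|y\|\leq\|j_t(\xi)y\|'\leq C\|y\|,\qquad\|j_t(\eta)^\dagger x\|\leq\|x\|'.
\end{equation}
The first inequality follows by pairing with $\xi^\vee$. Expanding in a basis of $U$, we see that $J_t$ is absolutely bounded for this norm. After increasing $C$, equation \eqref{e:cartan} gives
\begin{equation}\label{e:error}
\big\|\rho_t(g)x-e^{|g|}j_t(\xi_g)j_t(\eta_g)^\dagger x\big\|'\leq C\|x\|'\qquad(g\in G,\ x\in V).
\end{equation}

\subsection{Transversality}

Fix a metric on $\partial\XX\times\partial\XX$. If $\iota,\iota'$ are among the six embeddings $\iota_a^\pm$, set
\[
\Delta(\iota,\iota')=\{(\iota(p),\iota'(p)):p\in\partial\YY\}.
\]

\begin{lemma}\label{l:sliding}
There are absolute constants $\varepsilon,R_0>0$ with the following property. Let $g,g'\in G$ with $|g|,|g'|\geq R_0$, and suppose that
\[
|g\,\iota(h)|+|\iota'(h)^{-1}g'|\geq|g|+|g'|\qquad\text{for all }h\in W(1).
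\]
Then $([\eta_g],[\xi_{g'}])$ is at distance at least $\varepsilon$ from $\Delta(\iota,\iota')$.
\end{lemma}

\begin{proof}
Otherwise there are $\iota,\iota'$, a point $p\in\partial\YY$, and pairs $(g_k,g_k')$ satisfying the inequality, with $g_k^{-1}o\to\iota(p)$ and $g_k'o\to\iota'(p)$. Let $\beta,\beta'$ be the Busemann functions of these two points, normalised to vanish at $o$. Passing to the limit, we get $\beta(\iota(h)o)+\beta'(\iota'(h)o)\geq0$ for all $h\in W(1)$. But $W(1)$ is cocompact on $\YY$, so an orbit of $W(1)$ contains a sequence tending to $p$ at bounded distance from a ray. Along this sequence both terms tend to $-\infty$.
\end{proof}

\begin{lemma}\label{l:transverse}
There are absolute constants $c,\delta_0\in(0,1]$ such that the following holds when $\delta\leq\delta_0$. Let $t\neq t'$ be triples, and let $\eta,\xi\in U$ be isotropic unit vectors. If the triples have a common point $t_a=t'_b$, assume that $([\eta],[\xi])$ is at distance at least $\varepsilon$ from $\Delta(\iota_{t,a},\iota_{t',b})$. Then
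\[
\|j_t(\eta)^\dagger j_{t'}(\xi)y\|\geq c\|y\|\qquad\text{for all }y\in M'.
\]
\end{lemma}

\begin{proof}
Write $\eta=\eta_0+\sum_k\tau_kx_k$ and $\xi=\xi_0+\sum_k\tau_kx'_k$, where $\eta_0,\xi_0$ are in the $\HH$-span of $\alpha_1,\alpha_2$. Isotropy of $\eta$ means that
\[
\langle\eta_0,\eta_0\rangle+\sum_k|x_k|^2=\sqrt2\,\Big|\sum_kx_k\Big|^2 .
\]
So $\sum_k x_k\neq0$. We rescale $\eta$ and $\xi$ so that $\sum_kx_k=\sum_kx_k'=1$. By compactness, this changes the estimate by an absolutely bounded factor. The coordinates are now continuous functions of $[\eta]$ and $[\xi]$.

Define operators $M'\to V$ by
\[
Z=j_t(\eta_0)f_t^*+\sum_ke_{t_k}x_k,\qquad
Z'=j_{t'}(\xi_0)f_{t'}^*+\sum_ke_{t'_k}x'_k .
\]
Isotropy gives $Z^*Z=Z'^*Z'=\sqrt2$. By (R2) we have $u_{t,k}f_t^*=f_{t_k}^*+O(\delta)$. Together with \eqref{e:B}, this yields
\[
f_t\,j_t(\eta)^\dagger j_{t'}(\xi)\,f_{t'}^*=Z^*Z'-\sqrt2+O(\delta).
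\]
For a unit vector $y\in M'$, taking the real part of the Hilbert product with $y$ gives
\[
\|(\sqrt2-Z^*Z')y\|\geq\tfrac12\|Zy-Z'y\|^2 .
\]
So it is enough to show that $\|Zy-Z'y\|^2\geq c'-O(\delta)$ for an absolute $c'>0$.

If $t$ and $t'$ have no common point, the coordinates $t_1,t_2,t_3$ alone give $\|Zy-Z'y\|^2\geq\sum_k|x_k|^2\geq1/3$.

Suppose that $t_a=t'_b=i$. This is the only common point. Write
\[
\eta_0=s_{t,a}\alpha_az_1+\nu_az_2,\qquad\xi_0=s_{t',b}\alpha_bz'_1+\nu_bz'_2 .
\]
The component of $Zy-Z'y$ in $M^P\otimes\CC^2$ is
\[
\ell_i\big(u_{t,a}f_t^*z_1-u_{t',b}f_{t'}^*z_1'\big)y+\big(\ell_t(\nu_a)f_t^*z_2-\ell_{t'}(\nu_b)f_{t'}^*z'_2\big)y .
\]
The two terms are orthogonal. By (R2), the squared norm of the first is $2|z_1-z_1'|^2+O(\delta)$. By (R1), that of the second is at least $(|z_2|^2+|z'_2|^2)/3$. Adding the coordinates in $I$, we find that $\|Zy-Z'y\|^2$ is bounded below, up to $O(\delta)$, by
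\[
2|z_1-z_1'|^2+\frac{|z_2|^2+|z_2'|^2}{3}+|x_a-x'_b|^2+\sum_{k\neq a}|x_k|^2+\sum_{k\neq b}|x'_k|^2 .
\]
This is a continuous function on $\partial\XX\times\partial\XX$. It depends only on the pair $(\iota_{t,a},\iota_{t',b})$, and it vanishes exactly on $\Delta(\iota_{t,a},\iota_{t',b})$. Compactness gives $c'$.
\end{proof}

\subsection{Proof of Theorem \ref{t:anosov}}

Take $\delta=\delta_0$. Set $K=2C/c$, and choose $R\geq\max(R_0,1)$ such that
\begin{equation}\label{e:R}
e^{R/4}\geq C(K+1).
\end{equation}
Choose $n\geq n_0$ for which Lemma \ref{l:separation} holds with this $R$. None of these choices depends on $\cT$ or on the realisation. Write $\Lambda=\Lambda_n(\cT)$, and let $\lambda\in\Lambda\smallsetminus\{1\}$.

\medskip
\noindent\emph{A normal form.}
Write $\lambda=\gamma_1\cdots\gamma_m$, with $\gamma_k\in\Gamma_{t(k)}$ and $m$ minimal. Then $t(k)\neq t(k+1)$. If these two triples have a common point $t(k)_a=t(k+1)_b$, set $\iota_k=\iota_{t(k),a}$ and $\iota_k'=\iota_{t(k+1),b}$. Otherwise, and also for $k=0$ and $k=m$, let $\iota_k$ and $\iota'_k$ be the trivial homomorphism $G_*\to G$. View each $\gamma_k$ as an element of $\Gamma(n)$. Given $h_0,\dots,h_m\in W(1)$, put
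\[
g_k=\iota'_{k-1}(h_{k-1})^{-1}\,\gamma_k\,\iota_k(h_k)\in\Gamma(1).
\]
By \eqref{e:agree},
\[
\rho(\lambda)=\rho_{t(1)}(g_1)\cdots\rho_{t(m)}(g_m).
\]
If all the $h_k$ lie in $W(n)$, then $g_k\in\Gamma_{t(k)}$ and $\lambda=g_1\cdots g_m$ in $\Lambda$. In that case no $g_k$ is trivial, by minimality of $m$. Thus $\gamma_k\notin\iota'_{k-1}(W(n))\,\iota_k(W(n))$. By Lemma \ref{l:separation}, $|g_k|>R$ for \emph{every} choice of the $h_k$ in $W(1)$.

Now choose the $h_k\in W(1)$ so as to minimise $S=\sum_k|g_k|$. This is possible because $\Gamma(1)$ is discrete. Lemma \ref{l:sliding} then applies to each pair $(g_k,g_{k+1})$. Set $\Phi_k=j_{t(k)}(\xi_{g_k})$ and $\Psi_k=j_{t(k)}(\eta_{g_k})^\dagger$. Lemma \ref{l:transverse} gives
\begin{equation}\label{e:transverse}
\|\Psi_k\Phi_{k+1}y\|\geq c\|y\|\qquad(1\leq k<m,\ y\in M').
\end{equation}

We also have
\begin{equation}\label{e:length}
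|\lambda|_\Lambda\leq C_1S,
\end{equation}
with $C_1$ independent of $\lambda$. Indeed, multiplying each $h_k$ on the right by an element of a fixed finite set brings it into $W(n)$. This changes each $|g_k|$ by a bounded amount, and gives a factorisation of $\lambda$ in $\Lambda$. Since $|g_k|\geq1$, \eqref{e:length} follows from the \v Svarc--Milnor lemma for $\Gamma(n)$.

\medskip
\noindent\emph{Invariant cones.}
The next step is a cone argument of the kind used for dominated products of matrices (compare \cite{BPS}). For $x\in V$, put
\[
x_m=x,\qquad x_{k-1}=\rho_{t(k)}(g_k)x_k,\qquad y_k=e^{|g_k|}\Psi_kx_k .
\]
Then $x_0=\rho(\lambda)x$, and by \eqref{e:error},
\begin{equation}\label{e:step}
\|x_{k-1}-\Phi_ky_k\|'\leq C\|x_k\|'.
\end{equation}
Call the index $k$ \emph{expanding} if $\|y_k\|>K\|x_k\|'$. For such an index, the right side of \eqref{e:step} is at most $\frac c2\|y_k\|$. Hence \eqref{e:norms} gives
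\[
\tfrac c2\|y_k\|\leq\|x_{k-1}\|'\leq2C\|y_k\| .
\]
If moreover $k\geq2$, then \eqref{e:transverse} and the inequality $e^R>2K^2$ give
\[
\|y_{k-1}\|\geq\tfrac c2e^{|g_{k-1}|}\|y_k\|>2CK\|y_k\|\geq K\|x_{k-1}\|'.
\]
So $k-1$ is expanding too.

Let $V^+=j_{t(m)}(\eta_{g_m}^\vee)M'$. If $x=j_{t(m)}(\eta_{g_m}^\vee)y$ with $y\neq0$, then $y_m=e^{|g_m|}y$ and $\|x\|'\leq C\|y\|$. So $m$ is expanding, and hence so is every index. Using $S\geq mR$ and \eqref{e:R}, we obtain
\begin{equation}\label{e:fast}
\|\rho(\lambda)x\|'\geq(c/2)^me^S\|y\|\geq K^{-m}e^S\|x\|'\geq e^{3S/4}\|x\|'\qquad(x\in V^+).
\end{equation}
In particular $\rho(\lambda)\neq1$. Thus $\rho$ is faithful.

Let $V^-$ be the kernel of the linear map $V\to M'$, $x\mapsto y_1$. For $x\in V^-$, the index $1$ is not expanding, so no index is. By \eqref{e:step}, $\|x_{k-1}\|'\leq C(K+1)\|x_k\|'$ for all $k$. Therefore
\begin{equation}\label{e:slow}
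\|\rho(\lambda)x\|'\leq e^{S/4}\|x\|'\qquad(x\in V^-).
\end{equation}

\medskip
\noindent\emph{Conclusion.}
Suppose that $\Omega$ is finite, and put $\kappa=2|\Omega|=\dim M'$. Then $V^+$ has dimension $\kappa$ and $V^-$ has codimension at most $\kappa$. By \eqref{e:fast}, \eqref{e:slow} and the min-max principle,
\[
\frac{\sigma_\kappa(\rho(\lambda))}{\sigma_{\kappa+1}(\rho(\lambda))}\geq c_1e^{S/2},
\]
where $c_1>0$ depends only on the comparison between the two norms on $V$. By \eqref{e:length}, $\rho$ is $\kappa$-Anosov. Its matrices have entries in $\Z[\zeta]$ by \eqref{e:integral}, and determinant $1$ because $G$ is perfect.

For arbitrary $\Omega$, let $\Lambda^{(k)}$ be the kernel of the reduction of $\rho$ modulo $n^k\cA$. By \eqref{e:integral}, $\Lambda^{(1)}=\Lambda$. Each quotient $\Lambda^{(k)}/\Lambda^{(k+1)}$ is abelian of exponent dividing $n$. By induction, each $\Lambda^{(k)}$ is finitely generated and of finite index in $\Lambda$. Elements of $\cA$ have matrix entries in $\Z[\zeta]$, so $\bigcap_kn^k\cA=0$. Since $\rho$ is faithful, the $\Lambda^{(k)}$ have trivial intersection, and $\Lambda$ is residually finite. \qed

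\begin{remark}\label{r:rankone}
Suppose that $\Omega$ is a point, that the roots are real vectors, and that all the $u_{t,a}$, $f_i$ and $f_t$ equal $1$. We may then take $B_{ij}=\delta_{ij}-\sqrt2$ for all $i,j$. The matrix $B$ is real of signature $(N/2-1,1)$, and $\rho$ takes values in the quaternionic matrices preserving $B$. It is thus a faithful convex-cocompact representation into $\Sp(N/2-1,1)$.
\end{remark}

From now on, $\delta$ and $n$ are fixed as in Theorem \ref{t:anosov}, and we write $\Lambda(\cT)=\Lambda_n(\cT)$.

\section{Superrigidity and reflections}\label{s:superrigidity}

Let $\mathbf G$ and $\mathbf G_*$ be the $\mathbb Q$-groups obtained by restriction of scalars from the $\mathbb Q(\sqrt2)$-structures on $G$ and $G_*$. They are simply connected and almost $\mathbb Q$-simple, and $\mathbf G(\CC)$ is the product of two copies of $\Sp(10,\CC)$. We need the superrigidity theorems of Corlette \cite{Corlette} and Gromov--Schoen \cite{GS} in the following form. See \cite[Cor.~16.4.1]{Morris}, the proof of \cite[Thm.~8.1]{Kap}, and the summary in \cite[\S4]{TT}.

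\begin{theorem}\label{t:superrigidity}
Every linear representation of $\Gamma(n)$ over a field of positive characteristic has finite image. Every representation $\Gamma(n)\to\GL(d,\CC)$ coincides on a finite index subgroup with an algebraic morphism $\mathbf G(\CC)\to\GL(d,\CC)$.
\end{theorem}

\begin{definition}
A \emph{reflection model} of $\cT$ of dimension $d$ is a family $(r_i)_{i\in I}$ in $\GL(d,\CC)$ such that, for every triple $t$, the elements $r_{t_1},r_{t_2},r_{t_3}$ are the three involutions of a subgroup isomorphic to $\mathfrak S_3$.
\end{definition}

The three elements attached to a triple are thus distinct, and each one conjugates the other two to each other.

\begin{proposition}\label{p:model}
If $\Lambda(\cT)$ has a faithful representation of dimension $d$ over some field, then $\cT$ has a reflection model of dimension $d$.
\end{proposition}

\begin{proof}
The groups $\Gamma_t$ embed in $\Lambda(\cT)$, so the field has characteristic $0$. As $\Lambda(\cT)$ is finitely generated, we may assume that it is $\CC$. Let $\phi_t:\mathbf G(\CC)\to\GL(d,\CC)$ be the morphism given by Theorem \ref{t:superrigidity} for the restriction to $\Gamma_t$. If $t_a=t'_b$, then $\phi_t\circ\iota_{t,a}$ and $\phi_{t'}\circ\iota_{t',b}$ coincide on a finite index subgroup of $W(n)$. By the Borel density theorem, they coincide on $\mathbf G_*$.

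Let $r\in\mathbf G_*(\mathbb Q)$ be the reflection $\alpha\mapsto-\alpha$, $\tau\mapsto\tau$. For $i=t_a$, put $r_i=\phi_t(\iota_{t,a}(r))$. We have just seen that this depends only on $i$. The element $\iota_a^\pm(r)$ is the reflection in $\alpha_a$. The reflections in $\alpha_1,\alpha_2,\alpha_3$ are the involutions of a subgroup $\mathfrak S_3<\mathbf G(\mathbb Q)$. This subgroup has trivial centre and projects injectively to each factor of $\mathbf G(\CC)$. Since $\phi_t$ is non-trivial, its kernel has central projection to one of the factors. So $\phi_t$ is injective on $\mathfrak S_3$.
\end{proof}

\section{Undecidability}\label{s:proofs}

We will use the following observation several times.

\begin{lemma}\label{l:K4}
Let $r_{kl}=r_{lk}$, for distinct $k,l\in\{1,2,3,4\}$, be involutions such that $r_{kl}r_{lm}r_{kl}=r_{km}$ for all distinct $k,l,m$. Then $r_{12}$ commutes with $r_{34}$.
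\end{lemma}

\begin{proof}
Conjugating $r_{12}=r_{13}r_{23}r_{13}$ by $r_{34}$ gives $r_{14}r_{24}r_{14}=r_{12}$.
\end{proof}

\subsection{Encoding a group in a triple system}

Let $Q$ be given by a finite presentation, and let $w$ be a word which is non-trivial in $Q$. Let $\mathbb F$ be the free group on the generators of $Q$ and one more generator $y$, and put $\hat w=ywy^{-1}w^{-1}$. Let $\Sigma$ be the smallest set of reduced words which contains $\hat w$, the relators and all words of length at most $2$, and which is closed under taking inverses and subwords.

The triple system $\cT(Q,w)$ has a point $[k,l,g]$ for all $1\leq k<l\leq5$ and $g\in\Sigma$, except that we identify $[1,2,g]$ with $[1,2,1]$ when $g$ is a relator. Its triples, written with their signs, are
\[
\big(+[k,l,g],\,+[l,m,h],\,-[k,m,gh]\big)\qquad(k<l<m,\quad g,h,gh\in\Sigma),
\]
together with one \emph{special triple}
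\[
\big(+[1,5,1],\,+[1,5,\hat w],\,+[1,5,\hat w^{-1}]\big).
\]

\begin{proposition}\label{p:realise}
Let $\Omega$ be a quotient group of $Q$ in which $w$ is non-trivial. Then $\cT(Q,w)$ has a realisation over $\Omega$.
\end{proposition}

\begin{proof}
Left multiplication by $w$ has no fixed point on $\Omega$. Every cycle and every line has a proper colouring with three colours. So there is a function $\chi$ from $\Omega$ to the cube roots of unity with $\chi(x)\neq\chi(w^{-1}x)$ for all $x$. Define $\pi:\mathbb F\to\cU$ by letting the generators of $Q$ act by left translation, and $y$ by multiplication by $\chi$. Then $\pi$ kills the relators. The operator $z=\pi(\hat w)$ is multiplication by $\chi(x)/\chi(w^{-1}x)$, so $1+z+z^2=0$.

Assign to $[k,l,g]$ the root $e_k\pi(g)-e_l$. For an ordinary triple, take $(u_{t,1},u_{t,2},u_{t,3})=(\pi(h),1,1)$. The operators $\ell_{t,a}$ are then
\[
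e_k\pi(gh)-e_l\pi(h),\qquad e_l\pi(h)-e_m,\qquad e_m-e_k\pi(gh).
\]
For the special triple, take $(1,z,z^2)$, which gives
\[
e_1-e_5,\qquad e_1z^2-e_5z,\qquad e_1z-e_5z^2 .
\]
In both cases $\ell_{t,a}^*\ell_{t,b}=-1$ for $a\neq b$.
\end{proof}

\begin{proposition}\label{p:extract}
If $\cT(Q,w)$ has a reflection model of dimension $d$, then $w$ acts non-trivially in a complex representation of $Q$ of dimension at most $d^2$.
\end{proposition}

\begin{proof}
Let $r_{kl}(g)$ be the involution attached to $[k,l,g]$, and put $r_{lk}(g)=r_{kl}(g^{-1})$. For distinct $k,l,m$ in any order, and for $g,h,gh\in\Sigma$, we have
\begin{equation}\label{e:dowling}
r_{kl}(g)\,r_{lm}(h)\,r_{kl}(g)=r_{km}(gh).
\end{equation}
In this proof, $x$ and $x'$ denote words of length at most $1$. If $k,l,m,p$ are distinct, then
\begin{equation}\label{e:commute}
r_{kl}(x)\text{ commutes with }r_{mp}(x').
\end{equation}
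To see this, put $(g_k,g_l,g_m,g_p)=(x,1,x',1)$ and apply Lemma \ref{l:K4} to the involutions $r_{ab}(g_ag_b^{-1})$.

Until the last paragraph, all indices lie in $\{1,2,3,4\}$. Let $A_k$ be the group generated by the $r_{lm}(g)$ with $l,m\neq k$ and $g\in\Sigma$. Let $E_k\subset\Mat_d(\CC)$ be the space of matrices commuting with $A_k$. By \eqref{e:dowling} and induction on length, $A_k$ is generated by the $r_{lm}(x')$ with $l,m\neq k$. By \eqref{e:dowling} and \eqref{e:commute}, conjugation by $r_{kl}(x)$ maps these generators of $A_k$ into $A_l$. Symmetrically, it maps $A_l$ into $A_k$. So it exchanges $A_k$ with $A_l$, and $E_k$ with $E_l$.

Let $\theta_{kl}(g)$ be the restriction to $E_l$ of conjugation by $r_{kl}(g)$. Since $r_{kl}(g)\in A_m$, equation \eqref{e:dowling} gives
\[
r_{kl}(g)\,\big(\theta_{lm}(h)X\big)\,r_{kl}(g)=\theta_{km}(gh)X\qquad(X\in E_m).
\]
By induction on the length of $g$, it follows that $\theta_{kl}(g)$ is an isomorphism $E_l\to E_k$. Moreover,
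\begin{equation}\label{e:cocycle}
\theta_{kl}(g)\,\theta_{lm}(h)=\theta_{km}(gh).
\end{equation}
We also have $\theta_{kl}(1)\theta_{lk}(1)=\mathrm{id}$. Hence the maps $\theta_{kl}(1)$ identify all the $E_k$ consistently with $E_1$. Make this identification, and take $g=1$ or $h=1$ in \eqref{e:cocycle}. This shows that $\theta_{kl}(g)=\theta(g)$ does not depend on $k$ and $l$. So $\theta(g)\theta(h)=\theta(gh)$ whenever $g,h,gh\in\Sigma$. As $\Sigma$ is closed under subwords, $\theta$ is the restriction of a homomorphism $\mathbb F\to\GL(E_1)$. It kills every relator $g$, because $r_{12}(g)=r_{12}(1)$. It therefore gives a representation of $Q$ on $E_1$.

By \eqref{e:commute}, the matrix $r_{15}(1)$ lies in $E_1$. By \eqref{e:dowling}, the map $\theta(\hat w)=\theta_{12}(\hat w)\theta_{21}(1)$ sends it first to $r_{25}(1)$ and then to $r_{15}(\hat w)$. The special triple ensures that $r_{15}(\hat w)\neq r_{15}(1)$. Thus $\theta(\hat w)\neq1$, and so $\theta(w)\neq1$.
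\end{proof}

\subsection{Subdivision}

The system $\cT(Q,w)$ need not be sparse, and the realisations above need not be regular. We correct both defects by replacing each incidence with a long chain.

\begin{proposition}\label{p:subdivide}
From any triple system $\cT$ one can compute a sparse triple system $\cT'$ such that:
\begin{enumerate}
\item if $\cT'$ has a reflection model of dimension $d$, then so does $\cT$;
\item if $\cT$ has a realisation over $\Omega$, then $\cT'$ has a $\delta$-regular realisation over $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{link} from a point $i$ to a point $i'$ consists of nine new points and ten new triples. The new points are the pairs $\{k,l\}\subset\{1,\dots,5\}$ other than $\{1,2\}$. The triples are
\[
\big(+\{k,l\},\,+\{l,m\},\,-\{k,m\}\big)\qquad(1\leq k<l<m\leq5),
\]
where $\{1,2\}$ stands for $i$ when $m\in\{3,4\}$, and for $i'$ when $m=5$.

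Fix an integer $p\geq3\pi/\delta$. To build $\cT'$, keep the points of $\cT$. For each triple $t$ and each $a$, add new points $i_1,\dots,i_p$, put $i_0=t_a$, and add a link from $i_{j-1}$ to $i_j$ for $1\leq j\leq p$. Then replace $t$ by the triple $\tilde t$ formed by the endpoints $i_p$ of its three chains, with the signs of $t$. Two triples of one link share at most one point. Each triple of a link contains at most one of its two ends. The triples $\tilde t$ are pairwise disjoint. So $\cT'$ is sparse.

(1) It is enough to show that $r_i=r_{i'}$ for every link from $i$ to $i'$. By Lemma \ref{l:K4}, applied to $\{1,3,4,5\}$ and to $\{2,3,4,5\}$, the involution $r_{35}$ commutes with $r_{14}$ and $r_{24}$. So it commutes with $r_i=r_{14}r_{24}r_{14}$. Therefore
\[
r_i=r_{35}r_ir_{35}=r_{35}(r_{13}r_{23}r_{13})r_{35}=r_{15}r_{25}r_{15}=r_{i'} .
\]

(2) Consider the chain attached to $(t,a)$. Give each of its points $i_j$ the root $\ell_{t_a}=v_1-v_2$, where $v_1=e_ku$ and $v_2=e_lu'$. For each link in the chain, add three new coordinates to $P$, with inclusions $v_3,v_4,v_5$. Give the new point $\{k,l\}$, $k<l$, the root $v_k-v_l$. On the triples of the links, let all the unitaries be $1$. On $\tilde t$, use the given $u_{t,a}$. This is a realisation of $\cT'$.

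We check (R1). For the link triple on $\{k,l,m\}$, at the point $\{k,l\}$, the operator appearing in (R1) is $\pm(v_k+v_l-2v_m)/\sqrt6$. For two triples of the same link, the product is $\pm1/3$. In all other cases, one of the two triples is a link triple on $\{1,2,m\}$, and the common point is an end of this link. The roots of the other triple have no component in the coordinate of $v_m$. So the product has norm at most $\|v_1+v_2\|/\sqrt6=1/\sqrt3<2/3$.

We check (R2). Every permutation is a product of two permutations of order at most $2$. So every element of $\cU$ is a product of three elements of finite order. A unitary of finite order can be written $\exp(\sqrt{-1}H)$, where $H$ is a self-adjoint polynomial in it and $\|H\|\leq\pi$. Hence $1$ and $u_{t,a}^{-1}$ are joined by a path of unitaries in $\overline\cA$ of length at most $3\pi$. Choose points $1=f^{(0)},\dots,f^{(p)}=u_{t,a}^{-1}$ on this path, at consecutive distances at most $\delta$. Assign $f^{(j)}$ to the point $i_j$, and to the new points and the triples of the $j$-th link. Assign $1$ to each triple $\tilde t$. Then (R2) holds.
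\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:encoding}]
Let $H$ be Higman's group \cite{Higman}, which is finitely presented, infinite, and has no non-trivial finite quotient. Fix $h\in H\smallsetminus\{1\}$, and replace $(Q,w)$ by $(Q\times H,(w,h))$. All finite-dimensional representations of $H$ are trivial, so this affects neither the hypothesis of (1) nor the conclusion of (2). We may thus assume that $w\neq1$ in $Q$.

Let $\cT'$ be the subdivision of $\cT(Q,w)$ given by Proposition \ref{p:subdivide}, and let $\Lambda=\Lambda(\cT')$. A presentation of $\Lambda$ can be written down from $\cT'$, given presentations of $\Gamma(n)$ and $W(n)$ and words for the images of the generators of $W(n)$ under the $\iota_a^\pm$. These data and the integer $p$ are finite and independent of the input. So the required algorithm exists, although we have not made these data explicit.

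By Proposition \ref{p:hyperbolic}, $\Lambda$ is torsion-free and hyperbolic. By Propositions \ref{p:realise} and \ref{p:subdivide}, the system $\cT'$ has a $\delta$-regular realisation over $\Omega=Q$. So $\Lambda$ is residually finite by Theorem \ref{t:anosov}.

(1) If $w$ survives, we can take $\Omega$ finite. Theorem \ref{t:anosov} gives a faithful Anosov representation with image in $\SL(d,\Z[\zeta])$. This group embeds in $\SL(8d,\Z)$, since $\Z[\zeta]$ has rank $8$ over $\Z$.

(2) This follows from Propositions \ref{p:model}, \ref{p:subdivide}(1) and \ref{p:extract}.

(3) Let $t$ be the special triple, and let $\cT'_0$ be obtained from $\cT'$ by deleting $\tilde t$. The proof of Proposition \ref{p:hyperbolic} shows that $\Lambda=\Lambda(\cT_0')\ast_F\Gamma(n)$. Now take $\Omega$ to be a point and $\pi$ to be trivial in the formulas of Proposition \ref{p:realise}. They realise all the ordinary triples by real roots, with all unitaries equal to $1$. The construction of Proposition \ref{p:subdivide} then gives a realisation of $\cT'_0$ as in Remark \ref{r:rankone}. So $\Lambda_0=\Lambda(\cT_0')$ is isomorphic to a convex-cocompact subgroup of some $\Sp(k,1)$.
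\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:encoding} to the group of Theorem \ref{t:Slo}. The group $\Lambda$ has all four properties if $w$ survives. Otherwise it has none, since each of them implies that $\Lambda$ is linear. The set of words which do not survive is not recursively enumerable, because its complement is recursively enumerable but not recursive. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dimension}]
Suppose that the statement fails for a computable function $f$. Given $(Q,w)$, let $l$ be the length of the presentation produced by Theorem \ref{t:encoding}. By parts (1) and (2) of that theorem, $w$ survives if and only if it acts non-trivially in a complex representation of $Q$ of dimension at most $f(l)^2$. This condition amounts to the solvability over $\CC$ of one of finitely many systems of polynomial equations and inequations with integer coefficients. It is therefore decidable, which contradicts Theorem \ref{t:Slo}.
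\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).

\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

\bibitem{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992); addendum and correction, 43 (1996).

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem{BW} M. Bridson and H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. 202 (2015).

\bibitem{CST} R. Canary, M. Stover and K. Tsouvalas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. 51 (2019).

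\bibitem{Corlette} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem{DG} F. Dahmani and V. Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. 21 (2011).

\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Combination theorems in convex projective geometry}, arXiv:2407.09439.

\bibitem{DeT} S. Dey and K. Tsouvalas, \emph{Anosov representations of amalgams}, arXiv:2504.21802.

\bibitem{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem{DoT} S. Douba and K. Tsouvalas, \emph{Matrix entries, unipotents, and linearity of amalgams}, arXiv:2603.23969.

\bibitem{Dowling} T. Dowling, \emph{A class of geometric lattices based on finite groups}, J. Combin. Theory Ser. B 14 (1973).

\bibitem{Gromov} M. Gromov, \emph{Hyperbolic groups}, in Essays in Group Theory, Springer, 1987.

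\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{Higman} G. Higman, \emph{A finitely generated infinite simple group}, J. Lond. Math. Soc. 26 (1951).

\bibitem{IK} I. Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. 11 (2001).

\bibitem{Kap} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).

\bibitem{KLP1} M. Kapovich, B. Leeb and J. Porti, \emph{Morse actions of discrete groups on symmetric space}, arXiv:1403.7671.

\bibitem{KLP2} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).

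\bibitem{KY1} L. K\"uhne and G. Yashfe, \emph{Representability of matroids by $c$-arrangements is undecidable}, Israel J. Math. 252 (2022).

\bibitem{KY2} L. K\"uhne and G. Yashfe, \emph{On entropic and almost multilinear representability of matroids}, arXiv:2206.03465.

\bibitem{Labourie} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{Morris} D. Witte Morris, \emph{Introduction to Arithmetic Groups}, Deductive Press, 2015.

\bibitem{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, github.com/openai/math.

\bibitem{RTV} L. Rowen, M. Teicher and U. Vishne, \emph{Coxeter covers of the symmetric groups}, J. Group Theory 8 (2005).

\bibitem{Sela} Z. Sela, \emph{The isomorphism problem for hyperbolic groups I}, Ann. of Math. 141 (1995).

\bibitem{Slo} A. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika 20 (1981).

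\bibitem{TT} N. Tholozan and K. Tsouvalas, \emph{Linearity and indiscreteness of amalgamated products of hyperbolic groups}, Int. Math. Res. Not.; arXiv preprint, 2021.

\bibitem{TT2} N. Tholozan and K. Tsouvalas, \emph{Residually finite non linear hyperbolic groups}, arXiv:2207.14356.

\end{thebibliography}

\end{document}
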